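# A converse to Sunada's theorem and the size of isospectral families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two isospectral closed hyperbolic surfaces with a transcendental trace come from Sunada's construction, and in particular are commensurable. Consequently, outside a discrete subset of moduli space, a surface of genus $g$ is isospectral to at most $g^{C\log g}$ others. This is sharp up to the constant. We also obtain the optimal lower bound $x^{c\log x}$ for isospectral families of higher rank locally symmetric manifolds of volume at most $x$.

## 1. Results

A *surface* is a closed, connected, orientable hyperbolic surface $X=\Gamma\backslash\mathbb H$. By Huber's theorem, two surfaces are isospectral exactly when they have the same lengths of closed geodesics, with multiplicities [Bu].

Finite index subgroups $\Gamma,\Gamma'$ of a group $\Omega$ are *almost conjugate* if every element of $\Omega$ fixes as many points of $\Omega/\Gamma$ as of $\Omega/\Gamma'$. We call $(X,X')$ a *Sunada pair* if, after a conjugation, $\Gamma$ and $\Gamma'$ are almost conjugate in a discrete group $\Omega<\mathrm{Isom}(\mathbb H)$. Such surfaces are commensurable and isospectral [Su].

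**Previous work.** Wolpert [W] showed that surfaces outside a proper analytic subset of moduli space are determined by their spectra. Reid [R1] proved that isospectral arithmetic surfaces are commensurable. His question whether this holds without arithmeticity has remained open [R2, FM]. Pesce [P] proved a converse to Sunada's theorem for generic invariant Riemannian metrics on a given common cover. Katz and McReynolds [KM] determined the surfaces isospectral to many principal congruence surfaces.

Brooks, Gornet and Gustafson [BGG] constructed $g^{c\log g}$ mutually isospectral surfaces of genus $g$, for infinitely many $g$. The known upper bounds are $e^{720g^2}$, due to Buser [Bu], and $g^{154g}$, due to Parlier [Pa].

**Theorem A.** *Let $X=\Gamma\backslash\mathbb H$ and $X'=\Gamma'\backslash\mathbb H$ be isospectral. If some element of $\Gamma$ has transcendental trace, then $(X,X')$ is a Sunada pair.*

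**Theorem B.** *There is an absolute constant $C$ with the following property. Fix $g\ge2$ and $\epsilon>0$. For all but finitely many surfaces $X$ of genus $g$ and systole at least $\epsilon$:*

1. *every surface isospectral to $X$ forms a Sunada pair with $X$, and so is commensurable with it;*
2. *at most $g^{C\log g}$ surfaces are isospectral to $X$.*

*Every exceptional $X$ has only algebraic traces.*

The bound is sharp up to $C$. Indeed, the covers in [BGG] exist over any hyperbolic metric on their base, and are non-isometric for a generic one. We do not settle Reid's question for the countably many possible exceptions.

In higher rank, Belolipetsky and Linowitz [BLi] constructed $x^{c\log x/(\log\log x)^2}$ isospectral manifolds of volume at most $x$, excluding type $A_1$. They conjectured the same bound in type $A_1$ and asked whether the true rate is $x^{c\log x}$. We settle both points.

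**Theorem C.** *Let $H$ be a connected, centre-free semisimple Lie group without compact factors that contains an irreducible lattice. For some $c>0$ and all large $x$, there are $x^{c\log x}$ torsion-free irreducible cocompact lattices in $H$, of covolume at most $x$, whose locally symmetric manifolds are isospectral and pairwise non-isometric.*

For simple $H$ of real rank at least two, this matches the upper bound $x^{C\log x}$ for the number of all lattices [BLu]. That upper bound assumes the congruence subgroup and Margulis–Platonov conjectures, which are known outside types $A_n$, $D_4$ and $E_6$.

**Method.** A transcendental trace lets us deform both surfaces, and the deformed lengths are functions of the original length. In §§2–3 we find a combination of them that measures the time a closed geodesic spends away from a certain finite set of closed geodesics. The spectrum therefore recognizes geodesics that spiral around this set. In §4 we recover the configuration of its lifts from their traces.

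The use of crossings to constrain extremal geodesics follows ideas of Thurston [T], Guéritaud–Kassel [GK] and Bochi–Rams [BR]. The bookkeeping with Rauzy graphs and bispecial words comes from combinatorics on words [C].

The letters $c,C$ denote positive constants that may change from line to line.

## 2. Reduction to a finite graph

Let $X,X'$ be as in Theorem A and put $M=X\sqcup X'$. Closed geodesics of $M$ are oriented and need not be primitive. We identify them with conjugacy classes and write $\ell$ for length. Every construction made for $\Gamma$ is also made for $\Gamma'$.

### 2.1. The deformation

Lift both groups to $\mathrm{SL}_2(\mathbb R)$. Their entries generate a finitely generated field. Choose a transcendental absolute trace $\tau$, extend it to a transcendence basis, and replace $\tau$ by $\tau+t$. By the implicit function theorem, this embeds the field in the function field of a compact Riemann surface $V$. Each element takes its original value at a point $t=0$ and is real for small real $t$.

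We obtain representations $\rho_t$, quasi-Fuchsian for small $t$ and Fuchsian for small real $t$. Their length functions $\ell_t(\gamma)$ are holomorphic on a fixed disc, where $|\ell_t|\le C\ell$.

For each of the finitely many poles $v\in V$ of the generators, put
$$h_v(\gamma)=2\max\bigl(0,-\operatorname{ord}_v\operatorname{tr}\rho_t(\gamma)\bigr).$$
This is the translation length of $\gamma$ on the Bruhat–Tits tree at $v$. Since the deformation is a field embedding,
$$\ell_t(\gamma)\text{ and }h_v(\gamma)\text{ depend only on the number }\ell(\gamma).\tag{1}$$

Put $\dot\ell=\partial_t\ell_t|_{t=0}$. By Bloch's theorem, the image of $t\mapsto\ell_t(\gamma)$ contains a disc of radius $c|\dot\ell(\gamma)|$. So the trace $\pm2\cosh(\ell_t/2)$ has degree at least $c'|\dot\ell|$ on $V$. Thus $|\dot\ell|\le C\sum_vh_v$.

Let $\kappa=\sup\dot\ell/\ell$, which is positive. Choose $s>0$ so small that $I=[-s,s]$ lies well inside the disc and $q=(\ell_s-\ell)/s$ satisfies $|q-\partial_t\ell_t|\le\kappa\ell/10$ on $I$.

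Take a sequence along which $q/\ell$ tends to its supremum $\kappa'\ge0.9\kappa$. Along a subsequence, one of the $h_v$ is at least $c\ell$. Call it $h$, and call its tree $T$.

For small $\eta>0$, put $\mu=\sup(q+\eta h)/\ell$, so that $\mu\ge\kappa'+c\eta$. Then $E=\mu\ell-q-\eta h$ satisfies $\inf E/\ell=0$ and
$$\eta h\ge c\eta\ell-E,\qquad q\ge0.8\kappa\ell-E.\tag{2}$$

The letter $\nu$ will denote a nonzero, finitely supported signed measure on $I$, and $[t]$ the unit mass at $t$. We use the total variation norm. Put $\ell_\nu=\int\ell_t\,d\nu$ and $\nu_0=(\mu+1/s)[0]-(1/s)[s]$. Then $E=\ell_{\nu_0}-\eta h$.

### 2.2. The graph

Consider a directed graph whose edges are labelled by group elements. For a path $w$, let $|w|$ be its number of edges. Let $L_t(w)$ be the displacement of a base point of $\mathbb H$ by $\rho_t$ of its label.

**Proposition 1.** *There is a finite directed graph $G$ with strongly connected components and all in- and out-degrees at most two. Each component is labelled by $\Gamma$ or by $\Gamma'$. After rescaling $h$, the following hold.*

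**(G1)** *Paths give uniform quasi-geodesics in $\mathbb H$. Closed paths satisfy $h(\gamma)=|\gamma|$ and $\partial_t\ell_t(\gamma)\ge c|\gamma|$ on $I$.*

**(G2)** *Consider the bi-infinite paths through a vertex with two outgoing edges. Their backward endpoints, their forward endpoints via the first edge, and their forward endpoints via the second edge lie in three disjoint closed arcs. The same holds with time reversed.*

**(G3)** *Put $m(\nu)=\inf\ell_\nu(\gamma)/|\gamma|$, over closed paths, and $D_\nu=\ell_\nu-m(\nu)h$. If $\nu$ is near $\nu_0$, then $m(\nu)>0$ and $D_\nu\ge0$ on all closed geodesics of $M$. A closed geodesic with $D_\nu\le d$ consists of at most $C(d)$ arcs. Each has length at most $C(d)$ or follows a path $p$ of $G$ with $\int L_t(p)\,d\nu-m(\nu)|p|\le C(d)$.*

*Proof.* **Segments.** Fix equivariant uniform quasi-isometries of $\mathbb H$ for the $\rho_t$, and an equivariant Lipschitz map $\mathbb H\to T$. For a geodesic segment $\sigma$, let $\ell_t(\sigma)$ and $h(\sigma)$ be the distances between the images of its endpoints. Under cutting into $N$ pieces, $\ell_t$ is additive up to $O(N)$, and $h$ is subadditive.

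For every segment there is a closed geodesic with the same $h$ and the same $\ell_t$, up to $O(1)$; compare [AMS]. To see this, suppose the segment joins the base point to its image under $g$. Fix seven group elements $g_i$, any four of which are linearly independent matrices. For each of the two absolute values, the real one and the one defining $T$, the estimate $|\operatorname{tr}gg_i|\asymp\|g\|$ fails for at most three $i$. Any other $gg_i$ works.

Let $m^*(\nu)=\inf\ell_\nu/h$, over all closed geodesics. Since $\ell_{\nu_0}\ge c\ell$, we have $m^*(\nu)\to\eta$ as $\nu\to\nu_0$. Put $E_\nu=\ell_\nu-m^*(\nu)h$. By the preceding remarks there is $K$, uniform for $\nu$ near $\nu_0$, such that
$$E_\nu(\sigma)\ge-K,\qquad E_\nu(\gamma)\ge\sum_i\bigl(E_\nu(\sigma_i)-K\bigr)\tag{3}$$
whenever a segment or closed geodesic $\gamma$ is cut into segments $\sigma_i$.

Fix a large $R$. Call a segment of length $R$ *bad* if $E>10K$ on it. For $\nu$ sufficiently near $\nu_0$, a closed geodesic containing $N$ disjoint bad segments has $E_\nu\ge6KN$. Since $\inf E/\ell=0$, the compact invariant set $\mathcal K\subset T^1M$ of geodesics without bad segments is nonempty.

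Suppose $E\le11K$ on all segments of length $R$ in some geodesic. By (2) and (3), its shorter segments satisfy $h\ge c\ell-C$ and $q\ge0.8\kappa\ell-C$, with constants independent of $R$. For large $R$, the local-to-global principle shows that its image in $T$ is a uniform quasi-geodesic. If it is closed, then also $\partial_t\ell_t\ge c\ell$ on $I$.

**Coding.** A surface group cannot act freely on a simplicial tree. Hence $\mathcal K$ contains no component of $T^1M$, and so no ray that is dense in a component. Endpoints of such rays are dense in the circle.

We can therefore choose finitely many small disjoint transversals that every orbit of $\mathcal K$ meets within bounded time, and whose boundaries miss $\mathcal K$. Each is a product of an arc of backward endpoints and an arc of forward endpoints; compare [Bo]. Cover the endpoints that occur in $\mathcal K$ by small disjoint closed arcs, whose ends do not occur. Take these so small that a product of two of them determines the next and previous transversals and the corresponding deck transformations.

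Use these products as letters. Form the graph whose vertices and edges are the itineraries of $\mathcal K$ of lengths $n$ and $n+1$. For large $n$, its bi-infinite paths are shadowed by geodesics close to $\mathcal K$, to which the preceding estimates apply. Conversely, by compactness, a segment with no bad subsegment follows a path except near its ends.

A long past determines the backward arc of the next letter. So distinct outgoing edges have disjoint forward arcs, and symmetrically for incoming edges.

Along quasi-geodesics in a tree, the Busemann cocycle is locally constant. After passing to a higher block graph, $h$ is thus the sum of integer edge weights. Replace each vertex by an incoming and an outgoing binary tree respecting the order of the arcs. This gives (G2).

Discard the edges lying on no closed path; any path uses boundedly many of them. Since $h>0$ on closed paths, adding a rational coboundary makes all edge weights positive. Clear denominators and subdivide the edges. This gives (G1).

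**Proof of (G3).** Remove from a closed geodesic a maximal family of $N$ disjoint bad segments. What remains follows $O(N+1)$ paths, apart from length $O(N+1)$.

If $m(\nu)>m^*(\nu)$, this gives $E_\nu\ge c\ell-C(N+1)$. Combining this with $E_\nu\ge6KN$ and passing to powers gives $E_\nu\ge c'\ell$. That contradicts the definition of $m^*$. So $D_\nu=E_\nu$, and (G3) follows from (3). ∎

## 3. A functional with finitely many minimizing orbits

A *word* is a finite path in $G$. Let $\Sigma$ be the space of bi-infinite paths and $S$ the shift. The function $L_t$ is additive up to $O(1)$. Closing up a word and using (G1) gives
$$L_t(w)\ge c|w|-C,\qquad L_{t'}(w)-L_t(w)\ge c(t'-t)|w|-C\quad(t<t').\tag{4}$$
All levels below are tacitly large.

### 3.1. Crossings

Represent the forward endpoint of $x\in\Sigma$ under $\rho_t$ by a vector $v_t(x)$ of norm $\asymp1$, holomorphic in $t$. Define $\phi_t$ by
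$$\rho_t(x_0)v_t(Sx)=\pm e^{\phi_t(x)/2}v_t(x).$$
Limit sets move holomorphically, so we may arrange that $\phi_t$ is bounded and holomorphic on a disc containing $I$. It depends only on the future of $x$. Its oscillation on cylinders of length $N$ is $O(\theta^N)$, for some $\theta<1$. Its sum along a word is $L_t+O(1)$, and its sum around a closed path is $\ell_t$. For a word $e$, let $\phi_t(e)$ be its value at a chosen point of the cylinder of $e$.

A *transition* at a word $w$ is a word $awb$, where $a,b$ are edges. A *diagonal* is a pair $\{awb,a'wb'\}$ with $a\ne a'$ and $b\ne b'$. If $w$ is long and has two diagonals, (G2) shows that the geodesics through one diagonal always cross, and those through the other never do. We need two formulas.

**(S1)** Let $x^0,x^1$ be pasts of $w$ with different last edges, and let $y^0,y^1$ be futures with different first edges. If $u^a,v^b$ represent the endpoints of $x^awy^b$, then
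$$B_t:=\sum_{j\in\mathbb Z}\sum_{a,b}(-1)^{a+b}\phi_t\bigl(S^j(x^awy^b)\bigr)=2\log\left|\frac{(u^0\wedge v^0)(u^1\wedge v^1)}{(u^0\wedge v^1)(u^1\wedge v^0)}\right|.$$
The numerator and denominator differ by $(u^0\wedge u^1)(v^0\wedge v^1)$. So (G2) gives $|B_t|\asymp e^{-L_t(w)}$. Moreover, $B_t>0$ exactly when $x^0wy^0$ and $x^1wy^1$ cross.

**(S2)** If a collection of closed paths passes twice through $w$, we may *splice* it by exchanging the two continuations. This changes its total $\ell_t$ by $O(e^{-L_t(w)})$. If the two passages form a diagonal, it is replaced by the other one. The collection with the crossing diagonal is then the longer, by an amount $\asymp e^{-L_t(w)}$.

Indeed, a splice exchanges two loops $u,v$ with the loop $uv$, and
$$\cosh\tfrac{\ell_t(uv)}2=\cosh\tfrac{\ell_t(u)+\ell_t(v)}2+(\chi-1)\sinh\tfrac{\ell_t(u)}2\sinh\tfrac{\ell_t(v)}2.$$
Here $\chi$ is the cosine of the angle, or the hyperbolic cosine of the distance, between the axes.

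### 3.2. Minimizing sets

For a subshift $\Lambda\subset\Sigma$, the *level $n$ graph* $G_n(\Lambda)$ has the words of $\Lambda$ of length $n$ as vertices and those of length $n+1$ as edges. A *cycle* is a simple closed directed path. A *fork* is a vertex of out-degree two. A word is *bispecial* if it has two extensions in $\Lambda$ on each side. A level graph with first Betti number $b$ has at most $b$ forks and at most $2^b$ cycles.

A *current* is an integer function $\xi$ on words with $\xi(w)=\sum_a\xi(aw)=\sum_b\xi(wb)$. A closed path gives a current by counting occurrences per period. The values of a current on the transitions at $w$ form a matrix of size at most $2\times2$, whose row and column sums are values on shorter words.

We say that $\Lambda$ has *sign $+$* at $w$ if it does not contain the crossing diagonal there, and *sign $-$* if it does not contain the other diagonal. That diagonal is called *excluded*.

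Suppose $\Lambda$ has a sign at all words of length at least $n$. Each matrix of a current on $\Lambda$ then has at most three possible entries. Each entry is a row sum, a column sum, or a difference of two such sums. Hence
$$H_1(G_N(\Lambda);\mathbb Z)\longrightarrow H_1(G_n(\Lambda);\mathbb Z)$$
is injective with saturated image for $N\ge n$. The Betti numbers decrease to a limit, the *rank* of $\Lambda$. The number of forks is bounded, so $G_N(\Lambda)$ has $O(N)$ edges.

Let $\Lambda(\nu)$ be the subshift whose words are those occurring in closed paths with arbitrarily small $D_\nu$. We say that $t$ *dominates* at $w$ if $|\nu\{t\}|e^{-L_t(w)}$ exceeds a sufficiently large fixed multiple of the sum of the other such terms. By (4), the least point of the support of $\nu$ dominates at all sufficiently long words. We call it the *leading point*.

We use the Mañé lemma [Bou, CLT]. It says that a Hölder function $\phi$ on a transitive subshift of finite type, with nonnegative periodic sums, satisfies $\phi+u-u\circ S\ge0$ for some Hölder function $u$ with $\|u\|\le C\|\phi\|$.

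**Lemma 2.**

(a) *$\Lambda(\nu)$ is nonempty. If $t$ dominates at $w$, then $\Lambda(\nu)$ has the sign of $\nu\{t\}$ at $w$.*

(b) *Every edge of $G_N(\Lambda(\nu))$ lies on a cycle. Its closed paths satisfy $D_\nu(\gamma)\le C\|\nu\|\theta^N|\gamma|$.*

(c) *For fixed $n$ and $\nu'$ near $\nu$, we have $G_n(\Lambda(\nu'))\subset G_n(\Lambda(\nu))$.*

(d) *Let $Q$ have Betti number at most $B$ and at most $Bn$ edges. Consider all $\Lambda(\nu)$ that have a given sign from level $n$ on and whose level $n$ graph lies in $Q$. For $N\ge n$, they give at most $N^{C(B)}$ different level $N$ graphs.*

*Proof.* Choose $\bar\phi=\int\phi_t\,d\nu-m(\nu)+u-u\circ S\ge0$. Let $Z$ consist of the orbits on which $\bar\phi$ vanishes. It contains $\Lambda(\nu)$ and the support of any minimizing invariant measure.

If $x^0wy^0$ and $x^1wy^1$ lie in $Z$, then $\int B_t\,d\nu\le0$. This proves the sign assertion, even for $Z$. Hence the cycles of $G_N(Z)$ have length $O(N)$ and $D_\nu=O(N\theta^N)$. In particular, $\Lambda(\nu)$ is nonempty.

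Closed paths with sufficiently small $D_\nu$ lie in $G_N(\Lambda(\nu))$. Together with $\Lambda(\nu)\subset Z$, this gives (b).

For (c), suppose $\nu_j\to\nu$ and $w$ occurs in every $\Lambda(\nu_j)$. Pass to a subsequence along which the functions $u_j$ converge, and use their limit to define $Z$. For each $N$, the graph $G_N(\Lambda(\nu_j))$ eventually lies in $G_N(Z)$. So $w$ occurs in a cycle of every $G_N(Z)$, and hence in $\Lambda(\nu)$.

For (d), the level $N$ graph is the support of the sum of its cycles. This sum has mass $O_B(N)$, so its image in $H_1(Q;\mathbb Z)$ has polynomially many possibilities. The image determines the sum. Indeed, a nonnegative $2\times2$ matrix with a zero on a prescribed diagonal is determined by its row and column sums. ∎

### 3.3. Rigid measures

Call $\nu$ *rigid* if there is a function $f:I\to\mathbb R$ such that
$$\bigl|\ell_t(\gamma)/|\gamma|-f(t)\bigr|\le Ce^{-\sqrt N}\tag{5}$$
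for all $t\in I$, all $N$, and all closed paths $\gamma$ in $G_N(\Lambda(\nu))$. By (G1), $f(t')-f(t)\ge c(t'-t)$ for $t<t'$.

Let $\delta_N$ be the supremum of $|\sum_{e\in p}(\phi_t(e)-f(t))|$ over $t\in I$ and simple paths $p$ in $G_N(\Lambda(\nu))$. Removing cycles bounds the same sum for any path with $k$ edges by $\delta_N+O(ke^{-\sqrt N})$. Hence
$$\delta_{N'}\le\delta_N+O(N^2e^{-\sqrt N})\qquad(N\le N'\le N^2).\tag{6}$$
So $\delta_N$ has a finite limit $\delta$, the *deviation* of $\nu$. All sufficiently long words of $\Lambda(\nu)$ satisfy
$$\bigl|L_t(w)-f(t)|w|\bigr|\le\delta+C,\tag{7}$$
with $C$ independent of $\nu$.

**Lemma 3.** *Let $\|\nu\|\le B$, and let $n$ be large in terms of $B$. Suppose that the sets $\Lambda(\nu+z[t])$, for $0<z<1/n$ and $s/2\le t\le s$, satisfy the hypothesis of Lemma 2(d) with a common graph and sign at some level at most $n$. Then some such $\nu+z[t]$ is rigid, and (5) holds for it with $C=2$ when $N\ge n$.*

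*Proof.* Take two cycles in one of the possible level $N$ graphs, and put
$$g(t)=\ell_t(\gamma_1)/|\gamma_1|-\ell_t(\gamma_2)/|\gamma_2|.$$
These functions are holomorphic and uniformly bounded on a fixed disc. If the graph occurs for $(z,t)$, Lemma 2(b) gives
$$\Bigl|\int g\,d\nu+zg(t)\Bigr|\le C\theta^N.$$

Suppose $\max_I|g|>e^{-\sqrt N}$. By Jensen's formula and Cartan's lemma, the set of $t\in I$ with $|g(t)|\le e^{-N^{2/3}}$ has measure $O(e^{-cN^{1/6}})$. For any other $t$, the number $z$ is confined to an interval of length $O(\theta^Ne^{N^{2/3}})$.

Sum over the polynomially many pairs of cycles and over $N\ge n$. The excluded parameters have measure $o(1/n)$. For any remaining parameter and all $N\ge n$, any two cycles at level $N$ have averages within $e^{-\sqrt N}$. Decomposing closed paths into cycles gives (5). ∎

The next two lemmas give estimates that do not lose a factor of $|\gamma|$.

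**Lemma 4.** *Let $Q$ be a level graph. Suppose $\Phi=\ell_\nu-m|\cdot|$ is nonnegative on its closed paths, and that every edge lies on closed paths in $Q$ with arbitrarily small $\Phi$. Then every closed path $\gamma$ in $Q$ satisfies*
$$\Phi(\gamma)\le C\sum_w\int e^{-L_t(w)}\,d|\nu|(t),$$
*where the sum is over the passages of $\gamma$ through forks $w$.*

*Proof.* If there are no such passages, then $\Phi(\gamma)=0$. Otherwise cut $\gamma$ at them into paths $p_1,\dots,p_j$. Each $p_i$ is determined by its first edge, so it lies in a closed path $p_iq_i$ with arbitrarily small $\Phi$. With $j$ splices, these become $\gamma$ and $q_j\cdots q_1$. Now use (S2) and $\Phi(q_j\cdots q_1)\ge0$. ∎

Let $\nu$ be rigid, and let $\Lambda=\Lambda(\nu)$ have eventual sign $\varepsilon$. Call $n$ *stable* if $\Lambda$ has sign $\varepsilon$ from level $n$ on and the Betti number of $G_n(\Lambda)$ equals the rank. The maps on $H_1$ above level $n$ are then isomorphisms.

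A closed path $\gamma$ in $G_n(\Lambda)$ therefore determines a unique current $\gamma^\Lambda$ supported on $\Lambda$ that agrees with $\gamma$ on words of length $n+1$. Its values on words of length $N$ grow polynomially in $N$. This follows from Cramer's rule, since in bases given by spanning forests the isomorphism has bounded size and entries $O(N)$.

Put $\Phi_t=\varepsilon(\ell_t-f(t)|\cdot|)$.

**Lemma 5.** *Let $n$ be stable and let $\gamma$ be a closed path in $G_n(\Lambda)$. For all $t\in I$,*
$$0\le\Phi_t(\gamma)\le C\sum_we^{-L_t(w)},$$
*where the sum is over its passages through forks. If $\gamma$ does not lie in $G_{n+1}(\Lambda)$, then $\Phi_t(\gamma)\ge ce^{-L_t(w)}$ for some vertex $w$ of $\gamma$.*

*Proof.* Take $N$ large. Let $\xi$ consist of polynomially many copies of each cycle of $G_N(\Lambda)$, enough that $\gamma^\Lambda+\xi\ge0$ on words of length $N+1$.

Start with the collection $\gamma\cup\xi$. At levels $n,\dots,N-1$ in turn, splice until no excluded diagonal remains. By the uniqueness of matrices used in Lemma 2(d), after level $j$ the counts agree with $\gamma^\Lambda+\xi$ on words of length $j+2$.

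Every splice decreases $\Phi_t$. The final collection lies in $G_N(\Lambda)$ and has polynomial length. By (5), its total $\Phi_t$ tends to zero as $N\to\infty$, and so does that of $\xi$. Hence $\Phi_t(\gamma)\ge0$.

If $\gamma$ does not lie in $G_{n+1}(\Lambda)$, a splice is needed at level $n$, at a vertex of $\gamma$. This gives the lower bound. The upper bound follows from Lemma 4. ∎

### 3.4. Reversing the sign

**Lemma 6.** *Let $\nu$ be rigid, with leading point $t_0\le0$ and deviation at most $\delta$. Suppose $\Lambda=\Lambda(\nu)$ is infinite, with eventual sign $\varepsilon$ and rank at most $b$. Let $t_1\in I$ satisfy $t_1<t_0$.*

*There are $W=W(b,\delta,t_0-t_1)$ and rigid measures $\nu_r\to\nu$, defined for all large $r$ and with leading point $t_1$, such that $\tilde\Lambda=\Lambda(\nu_r)$ has these properties:*

(a) *$G_{r-W}(\tilde\Lambda)\subset G_{r-W}(\Lambda)$.*

(b) *$\tilde\Lambda$ has sign $-\varepsilon$ from level $r+W$ on.*

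(c) *Its rank is at most $(4^W+1)b$, and its deviation is at most $\delta+1$.*

(d) *Its function $\tilde f$ differs from $f$. In particular, $\Lambda$ and $\tilde\Lambda$ share no periodic orbit.*

*Proof.* For $0<z<1/r$ and $s/2\le t\le s$, consider
$$\nu'=\nu-\nu\{t_0\}e^{-r(f(t_0)-f(t_1))}[t_1]+z[t].$$
We first prove (a) and (b) for all $\tilde\Lambda=\Lambda(\nu')$. We will choose constants $k$, $W_1$ and $W$, in this order.

Suppose the last level $n$ with $G_n(\tilde\Lambda)\subset G_n(\Lambda)$ satisfies $n<r-W_1$. By Lemma 2(c), $n\to\infty$ with $r$, so $n$ is stable for $\nu$. Choose a cycle $\gamma$ of $G_{n+k}(\tilde\Lambda)$ that does not lie in $G_{n+1}(\Lambda)$. Put $a=|\nu\{t_0\}|e^{-nf(t_0)}$.

If $W_1$ is large in terms of $k$, then (7) shows that $t_0$ dominates at all words of $\tilde\Lambda$ with lengths in $[n,n+k]$. So $G_{n+k}(\tilde\Lambda)$ has at most $b$ forks. Lemma 4, (4) and (7) give
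$$D_{\nu'}(\gamma)\le Ce^{-ck}a.$$

On the other hand, $m(\nu')\le\int f\,d\nu'$, and $\gamma$ passes through each vertex of $G_n(\Lambda)$ at most $2^k$ times. So Lemma 5 gives
$$D_{\nu'}(\gamma)\ge\varepsilon\int\Phi_u(\gamma)\,d\nu'(u)\ge\bigl(c-C2^ke^{-c(t_0-t_1)W_1}-o(1)\bigr)a.$$
The term $o(1)$ comes from the points to the right of $t_0$. The constants $c,C$ depend only on $b$ and $\delta$. The two bounds conflict for large $k$ and then large $W_1$. This proves (a) for every $W\ge W_1$.

Every long word of $\tilde\Lambda$ now has its prefix of length $r-W_1$ in $\Lambda$. By (4) and (7), for large $W$ the point $t_1$ dominates at all words of $\tilde\Lambda$ of length at least $r+W$. This proves (b).

The graph $G_{r+W}(\tilde\Lambda)$ lies in the graph whose edges are the paths of length $2W+1$ in $G_{r-W}(\Lambda)$. That graph has $O(r)$ edges and Betti number at most $(4^W+1)b$. Lemma 3 therefore selects a rigid $\nu_r$ among the $\nu'$.

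By (a), $|f-\tilde f|=O(e^{-\sqrt r})$. Simple paths of $G_{r+W}(\tilde\Lambda)$ project to paths of length $O(r)$ in $G_{r-W}(\Lambda)$. So the quantity $\delta_{r+W}$ for $\nu_r$ is at most $\delta+o(1)$. The constants in (6) are uniform from this level on, which proves (c).

If $\tilde f=f$, then $m(\nu_r)=\int f\,d\nu_r$, and (5) gives $\Lambda\subset\tilde\Lambda$. Since $\Lambda$ is infinite, each of its level graphs has a strongly connected component that is not a cycle. So $\Lambda$ has arbitrarily long bispecial words. Each carries a diagonal, and that diagonal is excluded by (b). This contradiction proves (d). ∎

### 3.5. Reducing the rank

The following lemma is where the integrality of $h$ is essential.

**Lemma 7.** *There is $H=H(b,W)$ with the following property. If, in Lemma 6, $\Lambda$ has no periodic orbit of period at most $H$, then $\Lambda(\nu_r)$ has smaller rank than $\Lambda$ for some arbitrarily large $r$.*

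*Proof.* Call $r$ *free* if no bispecial word of $\Lambda$ has length in $[r-W,r+W]$.

For large $N$, the graph $G_N(\Lambda)$ has no cycle of length at most $H$. Bispecial words with lengths in $[N,N+H]$ are then simple paths between its branch vertices, so there are at most $C(b)$ of them. Thus, for large $H$, every sufficiently distant interval of length $H$ contains a free $r$.

For free $r$, put $n=r+W$ and $Q=G_n(\Lambda)$. If $aw$ and $wb$ occur in $\Lambda$ and $w$ is not bispecial, then $awb$ occurs. So Lemma 6(a) gives $G_n(\tilde\Lambda)\subset Q$, and the rank does not increase.

Suppose the ranks are equal for all large free $r$. Then $G_n(\tilde\Lambda)=Q$, and $n$ is stable for both sets. From now on, constants may depend on $\nu$ but not on $r$.

**Step 1: all cycles of $Q$ have length $\asymp n$.** Put $\psi=\varepsilon(\tilde f-f)$, and let $\tilde\Phi_t$ be the function of Lemma 5 for $\nu_r$. Each cycle $\gamma$ of $Q$ satisfies
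$$\psi(t)|\gamma|=\Phi_t(\gamma)+\tilde\Phi_t(\gamma).$$
Let $N(\gamma)$ be the last level at which $\gamma$ lies in the graphs of both sets. It is finite by Lemma 6(d). Applying Lemma 5 at that level, and then (7), gives
$$\psi(t)|\gamma|\asymp e^{-f(t)N(\gamma)}.\tag{8}$$

Compare two cycles at $t=s$ and at $t=-s$. Since $f(s)>f(-s)$, their values $N(\gamma)$ differ by $O(1)$, and their lengths are comparable. The cycles cover $Q$, which has $\asymp n$ edges. This proves the claim.

Put $N_0=\min N(\gamma)$. These cycles generate $H_1(G_{N_0}(\Lambda))$, so they cover that graph too. Hence $N_0=O(n)$.

**Step 2: an expansion of $\psi|\gamma|$.** At large levels, deleting the first letter maps forks injectively to forks. It is therefore eventually bijective. So the forks of $\Lambda$ at large levels are the suffixes of finitely many left-infinite words $p_i$. Fix two futures $y_i^0,y_i^1$ of $p_i$ in $\Lambda$ with different first edges.

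In the same way, the vertices of in-degree two are the prefixes of finitely many right-infinite words $q_k$. Fix two pasts $x_k^0,x_k^1$ of each, with different last edges.

A *bridge of type $(k,i)$* is a word $w$ that is a path in $Q$ from the prefix of $q_k$ to the suffix of $p_i$. Let $B_t(w)$ be the quantity in (S1) for the four paths $x_k^awy_i^b$.

Let $\xi_w$ be the current obtained from these four paths by counting occurrences with signs $(-1)^{a+b}$, cancelling position by position. It is supported on paths in $Q$ and vanishes on words of length at most $|w|+1$. At length $|w|+2$ it is the alternating $2\times2$ matrix at $w$. Its mass at length $N$ is $O(N)$.

For currents of polynomial mass, define $\langle\xi,\phi_t\rangle=\lim_N\sum_{|e|=N}\xi(e)\phi_t(e)$. The error at length $N$ is $O(N^C\theta^N)$. We have $\langle\xi_w,\phi_t\rangle=B_t(w)$. Also $\langle\gamma^\Lambda,\phi_t\rangle=f(t)|\gamma|$, by (5), because at level $N$ the current $\gamma^\Lambda$ is a combination of cycles with polynomial coefficients.

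The current $\varepsilon(\gamma^{\tilde\Lambda}-\gamma^\Lambda)$ vanishes on words of length at most $N_0+1$. Fix a large constant $K$. Subtract integer multiples of the $\xi_w$, one length at a time, until the remainder vanishes up to length $Kn$.

By Step 1 there are boundedly many bridges of length at most $Kn$. Their coefficients are also bounded. Indeed, the largest values of $\gamma^\Lambda$ and $\gamma^{\tilde\Lambda}$ grow only at lengths of bridges, where they at most double. Each $\xi_w$ is bounded in this range, since cycles of $Q$ have length at least $cn$.

The remainder has polynomial mass, uniformly in $r$. For large $K$ we obtain
$$\psi(t)|\gamma|=\sum_{N_0\le|w|\le Kn}n_w(\gamma)B_t(w)+O\bigl(e^{-n-N_0f(t)}\bigr),\tag{9}$$
with boundedly many terms and bounded integers $n_w(\gamma)$.

We claim that there are fixed functions $\alpha_{ki}$ such that these bridges satisfy
$$B_t(w)=e^{-f(t)|w|}\bigl(\alpha_{ki}(t)+O(e^{-\sqrt n/2})\bigr).\tag{10}$$
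Let $F^b(w)$ be the sum of $\phi_t$ along $w$ in $wy_i^b$. Both forward endpoints in (S1) are exponentially close to that of $q_k$. Since the matrices have determinant one,
$$B_t(w)=\beta_{ki}(t)\,e^{-(F^0(w)+F^1(w))/2}\bigl(1+O(e^{-cn})\bigr),$$
where $\beta_{ki}$ depends only on the type.

Let $w'$ be a bridge of the same type at a level $n'\in[n,n^2]$, of length $O(n')$. Such bridges exist because the components of the level graphs stabilize. Both $w$ and $w'$ are paths in $Q$ with the same end vertices. Closing them with the same path and using (5) gives
$$F^b(w)-F^b(w')=f(t)(|w|-|w'|)+O(n^2e^{-\sqrt n}).$$
Iterating along $n,n^2,n^4,\dots$ proves (10).

**Step 3: ratios of cycle lengths lie within $n^{-5}$ of a fixed finite set.** Suppose $\chi_n=|\gamma_1|/|\gamma_2|\to\chi$ along a sequence of our levels. Pass to a subsequence on which the types and coefficients in (9) are constant. We may also assume that each difference between two bridge lengths, or between a bridge length and $N_0$, is constant or diverges.

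Group together terms whose lengths differ by constants. For $a=1,2$, we get
$$e^{N_0f(t)}\psi(t)|\gamma_a|=\sum_{j\ge0}P_{aj}(t)e^{-d_jf(t)}+O(e^{-\sqrt n/2}).$$
The finitely many functions $P_{aj}$ are fixed, $d_0=0$, and $d_{j+1}-d_j\to\infty$. By (8), $P_{a0}>0$. Passing to the limit gives $P_{10}=\chi P_{20}$. Therefore
$$(\chi_n-\chi)\bigl(P_{20}(t)+o(1)\bigr)=\sum_{j\ge1}(P_{1j}-\chi P_{2j})(t)\,e^{-d_jf(t)}+O(e^{-\sqrt n/2}).$$

We claim that $\chi_n-\chi=O(e^{-\sqrt n/2})$. This is clear if all coefficients on the right vanish on $[-s,s)$. Otherwise, take the first $j$ whose coefficient is nonzero at some $t<s$, and choose $t'\in(t,s)$. Evaluating at $t$ and at $t'$ gives
$$e^{-d_jf(t)}\le C|\chi_n-\chi|+O(e^{-\sqrt n/2}),\qquad|\chi_n-\chi|\le Ce^{-d_jf(t')}+O(e^{-\sqrt n/2}).$$
Since $f(t')>f(t)$ and $d_j\to\infty$, the claim follows.

Consequently, every $\chi$ has a neighbourhood in which all ratios of sufficiently large level are within $n^{-5}$ of $\chi$. By Step 1 the ratios lie in a compact interval, which finitely many such neighbourhoods cover.

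**Step 4: contradiction.** Choose a large fixed number of our levels $n_1<n_2<\cdots$, with $n_{j+1}/n_j$ large but bounded, and let $n_1\to\infty$. By Step 3, two of them have the same number of cycles, and vectors of length ratios that agree up to $O(n_1^{-5})$. These ratios have denominators $O(n_1)$, so they are equal. The two vectors of cycle lengths are thus proportional.

The greatest common divisor of the cycle lengths generates the image of $|\cdot|:H_1(G_n(\Lambda);\mathbb Z)\to\mathbb Z$. It is the same at all stable levels. So the two vectors are equal, contradicting Step 1. ∎

**Proposition 8.** *There are rigid measures $\nu$ arbitrarily near $\nu_0$ for which $\Lambda(\nu)$ is finite.*

*Proof.* We stop as soon as we reach a finite set. All perturbations below can be taken arbitrarily small.

Lemma 3, with $Q$ a fixed level graph of $\Sigma$, gives a rigid measure near $\nu_0$ with leading point $0$. Apply Lemma 6 to it with $t_1=-s/2$. This gives measures of rank at most $B$ and deviation at most $\delta$, where $B$ and $\delta$ are independent of $r$.

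Put $W=W(B,\delta+B,s/(2B))$ and $H=H(B,W)$. For large $r$, Lemma 6(a) and (d) show that the new set has no periodic orbit of period at most $H$.

Now apply Lemma 7 repeatedly, moving the leading point left by $s/(2B)$ each time. By Lemma 6(a), no short periodic orbit appears. Each step raises the deviation by at most one and lowers the rank. The rank is always positive, so we reach a finite set in fewer than $B$ steps. ∎

## 4. Proof of Theorem A

Fix $\nu$ as in Proposition 8, close enough to $\nu_0$ for (G3), and put $D=D_\nu$. By (1), **$D$ is a function of length.**

Let $\mathcal O$ be the finite set of primitive closed geodesics underlying $\Lambda(\nu)$, with both orientations. On $\mathcal O$ we have $D=0$ and $h>0$. By rigidity, the lengths of these geodesics have a common integer multiple $2\log\zeta$.

Let $\mathcal A$ and $\mathcal A'$ be the sets of oriented lifts of the members of $\mathcal O$ in $X$ and in $X'$. We call them *lines*.

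Call a line *$R$-long* for a hyperbolic element $\gamma$ if its orthogonal projection to the axis of $\gamma$ is a bounded, positively oriented segment of length at least $R$. Projections of distinct lines overlap boundedly. So, for large $R$, the $R$-long lines are ordered along the axis. Let $r(\gamma)$ be their number modulo $\gamma$.

**Lemma 9.** *Let $R$ be large. Suppose $D(\gamma)\le d$ and $\gamma$ is not a power of a member of $\mathcal O$. Then $r(\gamma)\le C(d)$, and the projections of the $R$-long lines cover all but length $C(d,R)$ of $\gamma$.*

*Proof.* Use $\bar\phi$ and $Z$ from Lemma 2. For large $N$, every cycle of $G_N(Z)$ has very small $D$, and is therefore an orbit of the finite set $\Lambda(\nu)$. These orbits are disjoint. So a path in $G_N(Z)$ consists of boundedly many runs around them and boundedly many other edges.

By compactness, each word of length $N+1$ outside $Z$ forces $\bar\phi\ge c$ within a bounded distance. The paths in (G3) have bounded $\bar\phi$-sums, so they contain boundedly many such words. The lemma follows. ∎

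### 4.1. Chains

A *chain* of size $k\ge1$ is a tuple $\mathbf x=(\gamma;A_1,\dots,A_k)$. Here $\gamma\in\mathrm{PSL}_2(\mathbb R)$, and the $A_i$ are oriented geodesics of $\mathbb H$. With $A_{k+1}=\gamma A_1$, we require consecutive geodesics to have no common endpoint. It is a *$\Gamma$-chain* if $\gamma\in\Gamma$ and all $A_i\in\mathcal A$.

Let $N_\Gamma(\mathbf x)$ be the number of $\Gamma$-orbits of $\Gamma$-chains congruent to $\mathbf x$ under $\mathrm{Isom}(\mathbb H)$. It is finite, because pairs of lines at bounded distance form finitely many orbits. Put $\omega=N_\Gamma-N_{\Gamma'}$.

Let $\tau_i$ be the translation by $2\log\zeta$ along $A_i$. For $m\in\mathbb Z^k$, define the *twist* $\mathbf x(m)$ by
$$\gamma(m)=\tau_1^{m_1}\cdots\tau_k^{m_k}\gamma,\qquad A_i(m)=\tau_1^{m_1}\cdots\tau_{i-1}^{m_{i-1}}A_i.$$
Twisting is invertible, commutes with isometries, and preserves $\Gamma$-chains and $\Gamma'$-chains. So it preserves $\omega$. The same is true of cyclic rotation, and of *reversal*, which inverts $\gamma$ and reverses the order and orientations of the geodesics.

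Choose $g_i\in\mathrm{SL}_2(\mathbb R)$ taking the imaginary axis to $A_i$. Put $g_{k+1}=\gamma g_1$ and $b_i=g_i^{-1}g_{i+1}$. All entries of $b_i$ are nonzero. Twisting replaces $b_i$ by $\operatorname{diag}(\zeta,\zeta^{-1})^{m_i}b_i$. Reversal transposes the matrices and reverses their order. With cyclic indices,
$$\pm\operatorname{tr}\gamma(m)=\sum_{e\in\{\pm1\}^k}c_e\,\zeta^{e\cdot m},\qquad c_e=\prod_i(b_i)_{e_ie_{i+1}}\ne0.\tag{11}$$

**Lemma 10.** *The function $e\mapsto c_e$, up to an overall sign and a permutation of coordinates, determines the chain up to congruence, rotation and reversal.*

*Proof.* Let $p_i$ be the product of the diagonal entries of $b_i$. The off-diagonal entries have product $p_i-1$.

For $k\ge3$, take the mixed multiplicative second difference of $c_e$ in two coordinates. It equals $p_i/(p_i-1)\ne1$ for the coordinates $i,i+1$, and equals $1$ for non-adjacent coordinates. This recovers the cyclic order, up to reversal, and the $p_i$.

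For $k=2$, the products $p_1p_2$ and $(p_1-1)(p_2-1)$ are known. They determine $p_1,p_2$ up to the exchange effected by reversal.

In both cases, two chains with the same function have, after rotation or reversal, matrices whose entrywise ratios have rank one. Equality of the $c_e$ then gives $b_i'=d_i^{-1}b_id_{i+1}$ in $\mathrm{PGL}_2(\mathbb R)$, with $d_i$ diagonal and $d_{k+1}=d_1$. This is congruence.

For $k=1$, the diagonal entries determine $b_1$ up to diagonal conjugation. ∎

Call a chain *$R$-long* if $A_1,\dots,A_{k+1}$ are $R$-long for $\gamma$ and occur in this order.

**Lemma 11.** *The following hold for $\Gamma$-chains and $\Gamma'$-chains.*

(a) *As all $m_i\to\infty$, the value $D(\gamma(m))$ stays bounded. The chain becomes $R$-long for every $R$, and its projections cover all but a bounded length of $\gamma(m)$.*

(b) *Given $d$ and $\epsilon>0$, the following holds for large $R$. If the chain is $R$-long and $D(\gamma)\le d$, then $D(\gamma(m))\le D(\gamma)+\epsilon$ for all $m\ge0$.*

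*Proof.* (a) Expand the trace as in (11), for $\rho_t$ and over the valued field defining $T$. All coefficients are nonzero, and in each case a single term dominates. So $\ell_t(\gamma(m))$ and $h(\gamma(m))$ differ by $O(1)$ from $\sum m_i\ell_t(\tau_i)$ and $\sum m_ih(\tau_i)$. Since $D(\tau_i)=0$, the first assertion follows. The axis shadows a path made of long segments of the $A_i(m)$ with fixed junctions, which gives the others.

(b) By Lemma 9, $k\le C(d)$. For each $\rho_t$, the axis of $\gamma$ passes within $e^{-cR}$ of the axes of the $\tau_i$, in order and with nearly the same direction. Inserting the translations at these places gives
$$\ell_t(\gamma(m))=\ell_t(\gamma)+\sum m_i\ell_t(\tau_i)+O(ke^{-cR}).$$

Cut $\gamma$ at the ends of disjoint segments of length $R/3$, one in each projection. Every piece has $D\ge-K$, by (3). So the sum of $h$ over the pieces exceeds $h(\gamma)$ by at most $C(d)$. For large $R$, the axis of $\gamma$ in $T$ therefore shares an oriented edge with each axis of the $\tau_i$, in order. Hence $h(\gamma(m))=h(\gamma)+\sum m_ih(\tau_i)$. Again use $D(\tau_i)=0$. ∎

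**Proposition 12.** *The function $\omega$ vanishes identically.*

*Proof.* Suppose not. By Lemma 11(a), for some $d$ there is a chain with
$$\omega\ne0,\qquad\limsup_{m_1,\dots,m_k\to\infty}D(\gamma(m))<d.$$
By Lemma 9, such chains have bounded size. Choose one, $\mathbf x$, of maximal size $k$. Choose $\epsilon>0$ so that its upper limit is less than $d-\epsilon$.

Fix a large $R$. Put $m=n(1,2,\dots,2^{k-1})$, with $n$ large. Consider all closed geodesics of $M$ of length $\ell(\gamma(m))$. They all have $D<d-\epsilon$. Give the $p$-th power of a primitive geodesic weight $1/p$ in $X$ and weight $-1/p$ in $X'$. By isospectrality, the total weight is zero.

*Geodesics with $r>k$.* Each geodesic carries $\frac jp\binom rj$ orbits of $R$-long chains of size $j$. By Lemma 11(b) and the maximality of $k$, these chains have $\omega=0$ when $j>k$. So the weighted sum of $\binom rj$ vanishes for every $j>k$. The indicator of $r>k$ is a linear combination of these binomial coefficients. Thus the geodesics with $r>k$ have total weight zero.

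*Geodesics with $r\le k$.* We claim that, for large $n$, each has $r=k$, and that its $R$-long chain of size $k$ is congruent to a rotation or reversal of $\mathbf x(m)$.

Otherwise, take a sequence of counterexamples. Suppose first that they are not powers of members of $\mathcal O$. By Lemma 9, after passing to a subsequence, their chains of all $R$-long lines are congruent to $\mathbf y(m')$. Here $\mathbf y$ is a fixed chain of size $k'\le k$, and the coordinates of $m'$ are bounded below. So
$$\sum_ec_e\zeta^{e\cdot m}=\pm\sum_{e'}c'_{e'}\zeta^{e'\cdot m'}.$$

Pass to a subsequence on which the sign is fixed and every difference of exponents is constant or diverges. Group the terms whose exponents differ by constants. Each group must cancel exactly, as one sees by starting with the largest.

The $2^k$ terms on the left lie in different groups. Hence $k'=k$, and the terms match one by one. In particular, the subset sums of $m'$ equal those of $m$ up to $O(1)$. Reading them in increasing order shows that $m'$ is a permutation of $m$ up to $O(1)$, and that this permutation induces the matching. Lemma 10 now gives the congruence, a contradiction.

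A power of a member of $\mathcal O$ has trace $\pm(\zeta^a+\zeta^{-a})$, where $a$ is rational with bounded denominator. The same argument would then give $k=1$ and $c_+c_-=1$. This is impossible, since $b_1$ has nonzero off-diagonal entries. The claim is proved.

Conversely, for large $R$, Lemma 11(a) shows that any $\Gamma$- or $\Gamma'$-chain congruent to $\mathbf x(m)$ has no further $R$-long lines. So the geodesics with $r\le k$ have total weight $\frac jk\omega(\mathbf x)$, where $j\ge1$ counts the congruence classes of rotations and reversals of $\mathbf x(m)$. This is nonzero, a contradiction. ∎

### 4.2. The common orbifold

Every finite set of lines of one surface occurs in a chain. By Proposition 12, both $\mathcal A$ and $\mathcal A'$ are nonempty, and every finite subset of either is congruent to a subset of the other.

The isometries taking two given lines without common endpoints into $\mathcal A'$ form finitely many cosets of $\Gamma'$. So a single isometry takes all of $\mathcal A$ into $\mathcal A'$. Likewise, one takes $\mathcal A'$ into $\mathcal A$.

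An isometry $u$ with $u\mathcal A\subset\mathcal A$ satisfies $u\mathcal A=\mathcal A$. Indeed, for each radius choose a ball $B$ meeting the largest possible number of lines, with centre in a fixed compact fundamental domain. Then every line meeting $uB$ belongs to $u\mathcal A$. Now let the radius grow.

After a conjugation we may therefore assume $\mathcal A=\mathcal A'$. Its stabilizer $\Omega$ is discrete and contains $\Gamma$ and $\Gamma'$.

By the same finiteness of cosets, there is a finite set $\mathcal F\subset\mathcal A$ such that every isometry taking $\mathcal F$ into $\mathcal A$ lies in $\Omega$. Enlarge $\mathcal F$ so that only the identity fixes all its members.

Let $\gamma\in\Omega$ preserve orientation. Choose a chain $\mathbf x=(\gamma;A_1,\dots,A_k)$ of lines that includes $\mathcal F$. Then
$$N_\Gamma(\mathbf x)=\#\{\Gamma g\in\Gamma\backslash\Omega:\ g\gamma g^{-1}\in\Gamma\},$$
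which is the number of cosets fixed by $\gamma$. By Proposition 12, it is the same for $\Gamma'$. Orientation-reversing elements fix no cosets of either group. So $\Gamma$ and $\Gamma'$ are almost conjugate in $\Omega$. ∎

## 5. Proof of Theorem B

**Part 1.** Regard Teichmüller space as an open subset of the real points of the $\mathrm{SL}_2$-character variety $\mathcal X$, which is defined over $\mathbb Q$. By Mumford's theorem, the surfaces in question are represented by a compact subset. So there is a constant $C_0$ such that every isospectral pair in it admits a bijection of primitive conjugacy classes with two properties:

- it preserves $\operatorname{tr}^2$;
- it changes length in a fixed reference metric by a factor at most $C_0$.

Let $Y\subset\mathcal X^2$ be the set of all pairs admitting such a bijection; compare [W]. Each class has finitely many possible partners. By König's lemma, $Y$ is an intersection of finite unions of Zariski closed sets. So it is Zariski closed, and $Y(\mathbb R)$ has finitely many isolated points.

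Every other point of $Y(\mathbb R)$ has uncountable neighbourhoods, and so is a limit of transcendental points. By Theorem A, all but finitely many of our pairs are limits of Sunada pairs.

A limit of Sunada pairs is a Sunada pair. Indeed, $[\Omega:\Gamma]\le168(g-1)$, so the normal cores define covering surfaces of bounded genus and with systole bounded below. Along a subsequence, these covers and their finite group actions converge, with the same two almost conjugate subgroups. This proves part 1.

**Part 2.** Arithmetic surfaces have algebraic traces, and there are finitely many in each genus [B]. So assume that $X$ is non-arithmetic and satisfies part 1.

By Margulis's theorem, the commensurator $\Omega$ of $\Gamma$ in $\mathrm{Isom}(\mathbb H)$ is discrete. Put $n=[\Omega:\Gamma]\le168(g-1)$ and $U=\mathbb C[\Omega/\Gamma]$. Every surface isospectral to $X$ comes from a subgroup $\Gamma'<\Omega$ with $\mathbb C[\Omega/\Gamma']\cong U$.

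Choose a maximal chain of subgroups
$$\Omega=\Omega_0>\Omega_1>\dots>\Omega_j=\Gamma',\qquad j\le\log_2n.$$
The representation $\mathbb C[\Omega_i/\Omega_{i+1}]$ is contained in $U|_{\Omega_i}$.

In a primitive action, a normal subgroup acts either trivially or transitively. So the core of $\Omega_{i+1}$ in $\Omega_i$ is the kernel of any nontrivial irreducible constituent of $\mathbb C[\Omega_i/\Omega_{i+1}]$. Given $\Omega_i$, there are therefore at most $n$ possible cores.

We now use a theorem of Mann–Shalev and Pyber: for an absolute constant $b$, every finite group has at most $m^b$ core-free maximal subgroups of index $m$ [MS; L, Theorem 1.3]. Each step in the chain thus has at most $n^{b+2}$ choices. The number of possible $\Gamma'$ is $n^{O(\log n)}$. ∎

## 6. Proof of Theorem C

We replace the large finite fields in the Heisenberg construction of [BGG] by a Gilbert–Varshamov code in a product of fields. This removes the need for an inert prime, which was the obstacle in [BLi].

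**The lattices.** We use the class field tower construction of [BLu, §§3, 6, 8], summarized in [BLi, §5]. It provides number fields $k$ of degrees $d\to\infty$, with bounded ratios between successive degrees, and simply connected absolutely almost simple $k$-groups $\mathbf G$ with these properties:

- A principal arithmetic subgroup $\Delta=\mathbf G(k)\cap\prod_vP_v$ projects to an irreducible cocompact lattice in $H$ of covolume at most $C^d$.
- Except at one place of bounded residue characteristic, each $P_v$ is special, and it is hyperspecial if $v$ is unramified in a certain extension $l/k$.
- The absolute discriminant of $l$ is at most $C^d$.

Fix a large prime $p$. Let $\mathcal S$ be the set of places of $k$ above $p$ that are unramified over $\mathbb Q$ and in $l$. Put $R=\prod_{v\in\mathcal S}\mathbb F_v$ and $e=\dim_{\mathbb F_p}R$. We have $d-e\le2\operatorname{ord}_p\operatorname{disc}(l)$. So $e\ge d/2$ if $p$ is large, independently of $k$.

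**The code.** At most $2^ep^{e/2}\le p^{3e/4}$ elements $x\in R$ satisfy $\dim Rx\le e/2$. Choose an $\mathbb F_p$-subspace $U\subset R$ that is maximal among those containing no nonzero element of this kind. The translates of $U$ by these elements cover $R$, so $\dim U\ge e/4$.

Any two nonzero elements of $U$ generate ideals that intersect nontrivially, so their product is nonzero. Taking orthogonal complements for the trace form gives
$$Rx+U^\perp=R\qquad(0\ne x\in U).\tag{12}$$

**The subgroups.** Let $P_v(j)$ denote the $j$-th congruence subgroup. By strong approximation, $\Delta$ maps onto $F=\prod_{v\in\mathcal S}P_v/P_v(2)$, a group of order at most $C^d$.

The group $F$ contains the abelian subgroup $\prod_v\mathfrak g(\mathbb F_v)$. The highest roots give a copy of $\mathfrak{sl}_2(R)$ in it, with standard elements $\mathsf h,\mathsf e$. Conjugation by the root element with parameter $z\in R$ sends $x\mathsf h+y\mathsf e$ to $x\mathsf h+(y-2zx)\mathsf e$.

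For each $\mathbb F_p$-linear map $\alpha:U\to R/U^\perp$, put
$$F_\alpha=\{x\mathsf h+y\mathsf e:\ x\in U,\ y\in\alpha(x)\}.$$
These are at least $p^{d^2/64}$ distinct subgroups. By (12), for each $x$ a single conjugation takes the fibre of $F_0$ over $x$ onto that of $F_\alpha$. So all the $F_\alpha$ are almost conjugate in $F$.

Their preimages $\Delta_\alpha$ lie in a principal congruence subgroup at an unramified odd prime, and so are torsion-free. By Sunada's theorem, they give isospectral manifolds of volume at most $C^d$.

**Isometries.** We argue as in [BLu, §5]. An isometry from the manifold of $\Delta_\alpha$ to that of $\Delta_\beta$ commensurates $\Delta$. It is therefore induced by a $\mathbb Q$-automorphism $\vartheta$ of $\operatorname{Res}_{k/\mathbb Q}\mathbf G$.

The principal arithmetic subgroup $\vartheta^{-1}(\Delta)$ contains $\Delta_\alpha$. So its parahoric at $v$ contains $P_v$ for $v\notin\mathcal S$, and contains $P_v(2)$ for $v\in\mathcal S$. The fixed set of $P_v(2)$ in the building has bounded radius, and hence at most $|\mathbb F_v|^C$ facets. There are thus at most $C^d$ possibilities for $\vartheta^{-1}(\Delta)$.

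Each possibility determines $\vartheta$ up to the normalizer of $\Delta$. By the Kazhdan–Margulis lower bound for covolumes, $\Delta_\beta$ has index at most $C^d$ in that normalizer. So each isometry class occurs at most $C^d$ times.

We obtain $p^{d^2/64}C^{-d}$ pairwise non-isometric isospectral manifolds of volume at most $C^d$. Taking $d\asymp\log x$ proves the theorem. ∎
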